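\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Zh}{{\mathcal Z}}
\newcommand{\be}{\mathbf{1}}
\newcommand{\dimnuc}{\mathrm{dim_{nuc}}\,}
\newcommand{\rr}{\mathrm{rr}\,}
\newcommand{\sr}{\mathrm{sr}\,}
\newcommand{\her}{\mathrm{her}}
\newcommand{\Cu}{\mathrm{Cu}}

\newcounter{number}[section]
\renewcommand{\thenumber}{\arabic{section}.\arabic{number}}
\newcommand{\bn}{\medskip\noindent\refstepcounter{number}\thenumber\ }
\newenvironment{thms}{{\sc Theorem:} \it}{\par\smallskip}
\newenvironment{lms}{{\sc Lemma:} \it}{\par\smallskip}
\newenvironment{props}{{\sc Proposition:} \it}{\par\smallskip}
\newenvironment{dfs}{{\sc Definition:} \it}{\par\smallskip}
\newenvironment{remss}{{\sc Remarks:}}{\par}
\newenvironment{nots}{{\sc Notation:}}{\par}
\newenvironment{nproof}{\noindent{\sc Proof:}}{\mbox{}\hfill\rule[-.2ex]{.25em}{1.8ex}\par}

\begin{document}

\title[Nuclear dimension, real rank and stable rank]{Nuclear dimension,\\ real rank and stable rank}
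\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{section}{-1}

\begin{abstract}
We prove that the real rank of a $C^{*}$-algebra is at most its nuclear dimension. For separable unital $C^{*}$-algebras of finite nuclear dimension with stably finite simple quotients, we compute the real and the stable rank from the finite-dimensional representations, up to the distinction between the two lowest values. We also show that $\Zh$-stable $C^{*}$-algebras have real rank at most one.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Covering dimension has entered the theory of $C^{*}$-algebras along two different routes. Rieffel's stable rank \cite{Rie} and the real rank of Brown and Pedersen \cite{BP} count how many coordinates a map needs before it can be pushed off the origin. Decomposition rank \cite{KW} and nuclear dimension \cite{WZ} count the colours in an approximation by finite-dimensional algebras. For a compact metrizable space $X$, the real rank and the nuclear dimension of $C(X)$ are both equal to $\dim X$.

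In this paper we ask whether the second kind of dimension controls the first in general. The comparison of the two was begun in \cite{Win03}, and the answer is known for several classes. Algebras of nuclear dimension zero are locally finite-dimensional, so they have real rank zero. Both ranks were computed for $M_{k}(C(X))$ by Rieffel and by Beggs and Evans \cite{BE}, and for large classes of CCR algebras by Brown \cite{Bro}. Simple, separable, unital, infinite-dimensional algebras of finite nuclear dimension absorb the Jiang--Su algebra $\Zh$ \cite{Win12}, and therefore have real rank at most one by \cite{Ror04} and \cite{Zha}.

The structure theory has recently gone much further. The Toms--Winter conjecture has been settled, see \cite{EHSSTW}, and \cite{OAI} shows that finite nuclear dimension is equivalent to $\Zh$-stability for separable nuclear algebras without elementary subquotients. These results do not cover algebras in which type I and non-type I subquotients are mixed, and the ranks of an extension are not determined by those of the ideal and the quotient. To our knowledge it has remained open whether finite nuclear dimension implies finite real rank. Our first result (Theorem~\ref{main-rr}) answers this with the best possible bound.

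\bn\label{intro-rr}
\begin{thms}
For every $C^{*}$-algebra $A$ we have $\rr A \le \dimnuc A$.
\end{thms}

Under a finiteness hypothesis one can say much more (Theorem~\ref{main-formula}). Let $X_{k}$ denote the space of equivalence classes of $k$-dimensional irreducible representations of $A$, and put $d_{k}:=\dim X_{k}$. Suprema over $k$ are always taken over those $k \in \mathbb{N}$ for which $X_{k}$ is nonempty.

\bn\label{intro-formula}
\begin{thms}
Let $A$ be separable and unital, with $\dimnuc A \le n<\infty$. If some simple quotient of $A$ is not stably finite, then $\sr A=\infty$. Otherwise,
\begin{align*}
\max\{1,\rr A\}&=\max\Big\{1,\ \sup_{k}\Big\lceil \frac{d_{k}}{2k-1}\Big\rceil\Big\},\\
\max\{2,\sr A\}&=\max\Big\{2,\ \sup_{k}\Big\lceil \frac{d_{k}+2k-1}{2k}\Big\rceil\Big\},
\end{align*}
and in particular $\sr A \le \max\{2,\lfloor n/2\rfloor+1\}$.
\end{thms}

The closest earlier result is Brown's \cite{Bro}, which gives these formulas for subhomogeneous algebras and which we use. What is new is that the infinite-dimensional representations, type I or not, can raise the real rank only to one and the stable rank only to two.

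Our method for Theorem~\ref{intro-formula} draws on the proof by Ng and Winter \cite{NW} that finite nuclear dimension implies the corona factorization property. They cut one orthogonal piece for each colour out of a full multiplier projection, making sure at each step that the remainder is still full. Each colour then works in its own piece, so there are no cross terms, and the colours together cover the unit. The proof of Theorem~\ref{intro-rr} resembles this, with the $n+1$ coordinates of a self-adjoint tuple in place of the pieces. Colour $i$ opens a spectral gap in coordinate $i$, by means of Lin's theorem on almost commuting matrices \cite{Lin}. For Theorem~\ref{intro-formula} only two coordinates are available, and we cut the $n+1$ pieces out of the approximate cokernel of a column of length two. Here we also use Robert's comparison theorem \cite{Rob} and a divisibility result of Robert and Tikuisis \cite{RT}.

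Let us mention some special cases. Theorem~\ref{intro-formula} gives both formulas for all separable unital algebras of finite decomposition rank, since their quotients are quasidiagonal \cite{KW}. By Theorem~\ref{intro-rr} and \cite[Theorem~8.5]{WZ}, the real rank of the uniform Roe algebra of a discrete metric space of bounded geometry is at most the asymptotic dimension of the space. For nuclear $A$, Theorem~\ref{intro-rr} and \cite{OAI} yield $\rr(A\otimes\Zh)\le 1$ in the separable case. In \ref{Z-stable} we give a direct proof of this inequality which needs neither nuclearity nor separability. None of our proofs depends on \cite{EHSSTW} or \cite{OAI}.

Section~\ref{preliminaries} collects facts about Cuntz comparison. In Section~\ref{ranks} we recall the two ranks and give a criterion for computing them in a subhomogeneous quotient. Section~\ref{dimnuc} contains what we need about nuclear dimension, and the main results are proved in Section~\ref{main-results}.

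\section{Preliminaries}
\label{preliminaries}

\bn
\begin{nots}
For a positive element $a$ of a matrix algebra over $A$, we write $\her(a)$ for the hereditary subalgebra it generates and $[a]$ for its class in the Cuntz semigroup $\Cu(A)$. If $A$ is unital we put $u:=[\be_{A}]$. For $x,y\in\Cu(A)$ we write $x<_{s}y$ if $(r+1)x\le ry$ for some $r\in\mathbb{N}$. The matrix units of $M_{k}$ are denoted by $e_{ij}$.
\end{nots}

\bn\label{cuntz}
\begin{remss}
(i) We have $[a+b]\le[a]+[b]$, with equality if $a\perp b$. Also $[x^{*}x]=[xx^{*}]$, and $[a]\le[b]$ if $a\in\her(b)$.

(ii) Suppose $[a]\le[b]$ and $\varepsilon>0$. Then there is $\rho>0$ with $[(a-\varepsilon)_{+}]\le[(b-\rho)_{+}]$, and there is $w$ with $w^{*}w=(a-\varepsilon)_{+}$ and $ww^{*}\in\her(b)$. Conversely, if $[(a-\varepsilon)_{+}]\le[b]$ for all $\varepsilon>0$, then $[a]\le[b]$. See \cite[Proposition~2.4]{Ror92}.

(iii) By \cite[Proposition~2.1]{OPR}, $x<_{s}y$ holds if and only if $x$ is dominated by a multiple of $y$, and $f(x)<1$ for every additive order preserving map $f:\Cu(A)\to[0,\infty]$ with $f(y)=1$.
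\end{remss}

\bn\label{large}
\begin{lms}
Let $A$ be unital, with all simple quotients stably finite. Let $y\in M_{2}(A)_{+}$, $t\in\Cu(A)$ and $k\in\mathbb{N}$ satisfy
\[
2u\le[y]+u+t \quad\mbox{and}\quad 2kt\le ku.
\]
Then $Lx<_{s}[y]$ whenever $L\in\mathbb{N}$ and $x\in\Cu(A)$ satisfy $(2L+1)x\le u$.
\end{lms}

\begin{nproof}
The hypotheses give
\begin{equation}\label{e-large}
4ku\le 2k[y]+3ku.
\end{equation}
If $y$ were not full, it would vanish in some simple quotient. There we would have $4ku\le 3ku$, contradicting stable finiteness. So $u$ is dominated by a multiple of $[y]$. Any $f$ as in \ref{cuntz}(iii) with $f([y])=1$ is then finite on $u$, and \eqref{e-large} gives $f(u)\le 2$. Hence $f(Lx)\le 2L/(2L+1)<1$.
\end{nproof}

\section{Real rank and stable rank}
\label{ranks}

\noindent
After recalling the definitions, we isolate a comparison property which allows both ranks to be read off from a subhomogeneous quotient.

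\bn
A tuple $(a_{1},\ldots,a_{m})$ in a unital $C^{*}$-algebra is called unimodular if $\sum_{i}a_{i}^{*}a_{i}$ is invertible. Equivalently, no state vanishes on this sum.

\smallskip\noindent
\begin{dfs}
A unital $C^{*}$-algebra $A$ has $\sr A\le m$ if the unimodular $m$-tuples are dense in $A^{m}$. It has $\rr A\le m-1$ if the unimodular self-adjoint $m$-tuples are dense in $(A_{\mathrm{sa}})^{m}$. The ranks of a nonunital algebra are those of its unitization.
\end{dfs}

\bn\label{rank-facts}
\begin{remss}
(i) Neither rank increases on passing to an ideal or a quotient; see \cite[Section~4]{Rie} and \cite{ElH}.

(ii) If a unital $C^{*}$-algebra has a simple quotient which is not stably finite, then its stable rank is infinite. Indeed, some matrix algebra over that quotient contains two isometries with orthogonal ranges, so \cite[Theorem~6.1 and Proposition~6.5]{Rie} apply.

(iii) If $A$ is nonzero, separable, unital and subhomogeneous, then by \cite{Bro}
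\[
\rr A=\sup_{k}\Big\lceil \frac{d_{k}}{2k-1}\Big\rceil \quad\mbox{and}\quad \sr A=\sup_{k}\Big\lceil \frac{d_{k}+2k-1}{2k}\Big\rceil.
\]
\end{remss}

\bn\label{def-room}
\begin{dfs}
Let $K\in\mathbb{N}$. A unital $C^{*}$-algebra $A$ has property $(R_{K})$ if, for all $z\in A_{+}$ and $y\in M_{2}(A)_{+}$,
\[
K[z]\le u \quad\mbox{and}\quad 2u\le[y]+u+2[z] \qquad\mbox{imply}\qquad [z]\le[y].
\]
\end{dfs}

Clearly $(R_{K})$ implies $(R_{K'})$ for $K'\ge K$.

\bn\label{density}
Mapping an approximate kernel into an approximate cokernel is a familiar way of making a column left invertible. The next lemma does this for one small piece at a time, using only self-adjoint perturbations.

\smallskip\noindent
\begin{lms}
Let $A$ have $(R_{K})$, let $z\in A$ be a positive contraction with $K[z]\le u$, and let $\theta>0$. Let $U(z,\theta)$ be the set of pairs $(a_{1},a_{2})\in A^{2}$ such that every state $\omega$ with $\omega(a_{1}^{*}a_{1}+a_{2}^{*}a_{2})=0$ satisfies $\omega(z)<\theta$.

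Then $U(z,\theta)$ is open. Moreover, any pair can be moved into $U(z,\theta)$ by adding arbitrarily small self-adjoint elements to its entries.
\end{lms}

\begin{nproof}
The complement of $U(z,\theta)$ is closed, since the state space is weak$^{*}$ compact.

Fix $(a_{1},a_{2})$ and $\delta>0$, and choose $\eta>0$ with
\begin{equation}\label{e-eta}
(1+2\delta)\eta^{\frac12}<\delta\theta/2.
\end{equation}
Let $T\in M_{2,1}(A)$ be the column with entries $a_{1},a_{2}$, and put
\[
S:=TT^{*}+(z\oplus z)\in M_{2}(A), \qquad y:=(\eta-S)_{+}.
\]
Since $y+S$ is invertible and $[TT^{*}]=[T^{*}T]\le u$, we have $2u\le[y]+u+2[z]$. By $(R_{K})$ and \ref{cuntz}(ii), there is a column $w\in M_{2,1}(A)$, with entries $w_{1},w_{2}$, such that
\[
w^{*}w=(z-\theta/2)_{+} \quad\mbox{and}\quad ww^{*}\in\her(y).
\]
Then $\|w\|\le 1$. In any representation the range of $w$ lies in the spectral subspace of $S$ for $[0,\eta]$, so $\|w^{*}Sw\|\le\eta$. It follows that
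\[
\|w^{*}T\|^{2}\le\eta \quad\mbox{and}\quad \|w_{j}^{*}zw_{j}\|\le\eta \quad (j=1,2).
\]
As $w_{j}^{*}w_{j}\le z$, we also get
\[
\|w_{j}^{2}\|^{2}=\|w_{j}^{*}(w_{j}^{*}w_{j})w_{j}\|\le\eta.
\]

Now set $a_{j}':=a_{j}+\delta(w_{j}+w_{j}^{*})$. Then
\[
w_{1}^{*}a_{1}'+w_{2}^{*}a_{2}'=w^{*}T+\delta(z-\theta/2)_{+}+\delta\big((w_{1}^{*})^{2}+(w_{2}^{*})^{2}\big).
\]
If a state $\omega$ vanishes on $a_{1}'^{*}a_{1}'+a_{2}'^{*}a_{2}'$, then it vanishes on the left hand side by the Cauchy--Schwarz inequality. Hence
\[
\delta\,\omega((z-\theta/2)_{+})\le(1+2\delta)\eta^{\frac12},
\]
and \eqref{e-eta} gives $\omega(z)<\theta$. So $(a_{1}',a_{2}')\in U(z,\theta)$, while $\|a_{j}'-a_{j}\|\le 2\delta$.
\end{nproof}

\bn\label{criterion}
Let $J_{K}$ be the intersection of the kernels of all irreducible representations of $A$ of dimension less than $K$, with $J_{K}=A$ if there are none. The irreducible representations of $A/J_{K}$ are precisely those of $A$ of dimension less than $K$.

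\smallskip\noindent
\begin{props}
If $A$ is unital and has $(R_{K})$, then
\[
\rr A\le\max\{1,\rr(A/J_{K})\} \quad\mbox{and}\quad \sr A\le\max\{2,\sr(A/J_{K})\}.
\]
\end{props}

\begin{nproof}
Let $m\ge 2$, and let $(a_{1},\ldots,a_{m})$ be unimodular modulo $J_{K}$. We show that it can be made unimodular by adding arbitrarily small self-adjoint elements to $a_{1}$ and $a_{2}$. Both inequalities follow, because an approximation in $A/J_{K}$ lifts to an approximation in $A$, self-adjoint if desired.

Put $h:=\sum_{i}a_{i}^{*}a_{i}$, and let $P$ be the set of positive contractions $z\in A$ with $K[z]\le u$. The states which vanish on $h$ and on $P$ form a compact face of the state space. Suppose this face is nonempty. Then it contains a pure state $\omega$, with GNS representation $\pi$ and cyclic vector $\xi$. Since $\pi(h)\xi=0$ and $h$ is invertible modulo $J_{K}$, the dimension of $\pi$ is at least $K$.

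Choose a $K$-dimensional subspace $V$ containing $\xi$. Identify $B(V)$ with $M_{K}$ in such a way that $e_{11}\xi=\xi$. By Kadison's transitivity theorem, the $C^{*}$-algebra of those $a\in A$ for which $V$ reduces $\pi(a)$ maps onto $B(V)$. The cone over $M_{K}$ is projective \cite{Lor}, so the identity of $M_{K}$ lifts to a c.p.c.\ order zero map $\varphi:M_{K}\to A$. Then $\varphi(e_{11})\in P$ and $\omega(\varphi(e_{11}))=1$, a contradiction.

So the face is empty. By compactness there are $z_{1},\ldots,z_{l}\in P$ and $\gamma>0$ with
\[
h+z_{1}+\ldots+z_{l}\ge 2\gamma.
\]
Apply Lemma~\ref{density} to $z_{1},\ldots,z_{l}$ in turn, with $\theta:=\gamma/l$. At each step take the perturbation so small that the pair stays in the open sets already reached. We obtain a tuple $(a_{1}',a_{2}',a_{3},\ldots,a_{m})$, as close to the given one as we wish, with $(a_{1}',a_{2}')\in\bigcap_{j}U(z_{j},\theta)$. Let $h'$ be the analogue of $h$ for this tuple; we may assume $h'+\sum_{j}z_{j}\ge\gamma$. A state vanishing on $h'$ would take a value less than $\gamma$ on $h'+\sum_{j}z_{j}$. Hence $h'$ is invertible.
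\end{nproof}

\section{Nuclear dimension and comparison}
\label{dimnuc}

\noindent
Here we state the results on nuclear dimension that will be used, and observe that the colours form a central partition of unity.

\bn
The following definition is due to Winter and Zacharias \cite{WZ}.

\smallskip\noindent
\begin{dfs}
We write $\dimnuc A\le n$ if the identity of $A$ is a point-norm limit of maps $\sum_{i=0}^{n}\varphi^{(i)}\psi^{(i)}$. Here the $\psi^{(i)}:A\to F^{(i)}$ are c.p.c.\ maps into finite-dimensional $C^{*}$-algebras, and the $\varphi^{(i)}:F^{(i)}\to A$ are c.p.c.\ order zero maps. The index $i$ is called the colour.
\end{dfs}

By \cite[Section~2]{WZ}, the bound $\dimnuc A\le n$ passes to quotients, hereditary subalgebras, matrix algebras and the unitization. Every countable subset of $A$ lies in a separable subalgebra satisfying the same bound. For separable continuous trace algebras, the nuclear dimension is the covering dimension of the spectrum.

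\bn\label{colours}
Write $A_{\infty}:=\prod_{\mathbb{N}}A/\bigoplus_{\mathbb{N}}A$, and regard $A$ as the subalgebra of constant sequences. The following is essentially contained in \cite{WZ}; see also \cite[Proposition~2.2]{Rob}.

\smallskip\noindent
\begin{props}
Let $A$ be separable and unital, with $\dimnuc A\le n$. For $i=0,\ldots,n$ there are algebras $Q^{(i)}=\prod_{j}F^{(i)}_{j}/\bigoplus_{j}F^{(i)}_{j}$, with all $F^{(i)}_{j}$ finite-dimensional, and c.p.c.\ order zero maps
\[
\psi^{(i)}:A\to Q^{(i)}, \qquad \varphi^{(i)}:Q^{(i)}\to A_{\infty},
\]
such that the elements $h_{i}:=\varphi^{(i)}\psi^{(i)}(\be)$ satisfy
\[
\sum_{i=0}^{n}h_{i}=\be \quad\mbox{and}\quad \varphi^{(i)}\psi^{(i)}(a)=h_{i}a=ah_{i} \quad (a\in A).
\]
\end{props}

\begin{nproof}
By \cite[Proposition~3.2]{WZ} there are such order zero maps for which the c.p.\ maps $\vartheta_{i}:=\varphi^{(i)}\psi^{(i)}$ add up to the inclusion of $A$. Let $v\in A$ be a unitary. The positive matrices
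\[
G_{i}:=\begin{pmatrix}h_{i}&\vartheta_{i}(v)\\ \vartheta_{i}(v^{*})&h_{i}\end{pmatrix}
\quad\mbox{add up to}\quad
\begin{pmatrix}\be&v\\ v^{*}&\be\end{pmatrix},
\]
which annihilates the column with entries $v$ and $-\be$. By positivity each $G_{i}$ annihilates this column, so $\vartheta_{i}(v)=h_{i}v$. Taking linear combinations and adjoints completes the proof.
\end{nproof}

\bn\label{comparison}
Part (i) below is the main result of \cite{Rob}, and part (ii) is \cite[Proposition~3.2(i)]{RT}.

\smallskip\noindent
\begin{props}
Let $D$ be a separable $C^{*}$-algebra with $\dimnuc D\le n$, and put $N:=2(n+1)$.
\begin{enumerate}
\item[(i)] If $x,y_{0},\ldots,y_{n}\in\Cu(D)$ and $x<_{s}y_{j}$ for all $j$, then $x\le y_{0}+\ldots+y_{n}$.
\item[(ii)] Suppose that every irreducible representation of $D$ has dimension at least $\kappa$. Let $d\in D$ be strictly positive and let $\sigma>0$. Then there are c.p.c.\ order zero maps $\varrho^{(1)},\ldots,\varrho^{(N)}:M_{\kappa}\to D$ with
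\[
[(d-\sigma)_{+}]\le\Big[\sum_{l=1}^{N}\varrho^{(l)}(\be_{\kappa})\Big].
\]
\end{enumerate}
\end{props}

\section{The main results}
\label{main-results}

\noindent
We first prove Theorem~\ref{intro-rr}, then verify $(R_{K})$ and deduce Theorem~\ref{intro-formula}.

\bn\label{signs}
Lin's theorem \cite{Lin} (see also \cite{FR}) says that for every $\varepsilon>0$ there is $\delta>0$, independent of the matrix size, with the following property: two self-adjoint contractive matrices whose commutator has norm less than $\delta$ are within $\varepsilon$ of two commuting self-adjoint matrices. Consequently, commuting self-adjoint elements of $Q^{(i)}$ lift to commuting self-adjoint elements of $\prod_{j}F_{j}^{(i)}$.

\smallskip\noindent
\begin{lms}
In the situation of Proposition~\ref{colours}, let $a\in A$ be self-adjoint and let $i\in\{0,\ldots,n\}$. Then there is a self-adjoint contraction $g\in A_{\infty}$ with
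\[
g^{2}=h_{i}^{2} \quad\mbox{and}\quad ga=ag\ge 0.
\]
\end{lms}

\begin{nproof}
We drop the index $i$. Since $\psi$ has order zero, $p:=\psi(\be)$ commutes with $b:=\psi(a)$ by the structure theorem for order zero maps \cite{WZ0}. Lift $p$ and $b$ to commuting self-adjoint sequences $(p_{j})$ and $(b_{j})$.

Let $s_{j}\in F_{j}$ be the self-adjoint unitary which is $1$ on the nonnegative and $-1$ on the negative spectral subspace of $b_{j}$. It commutes with $p_{j}$, and $s_{j}b_{j}\ge 0$. So $(s_{j})$ defines a self-adjoint unitary $s\in Q$ with
\[
sp=ps \quad\mbox{and}\quad sb\ge 0.
\]
Put $g:=\varphi(sp)$, which is a self-adjoint contraction.

By \cite{WZ0} there is a $*$-homomorphism $\pi:Q\to(A_{\infty})^{**}$ such that $\varphi(xy)=\pi(x)\varphi(y)=\varphi(x)\pi(y)$ for all $x,y\in Q$. Thus $g=\pi(s)h=h\pi(s)$, and so $g^{2}=h^{2}$. By Proposition~\ref{colours},
\[
ga=\pi(s)ha=\pi(s)\varphi(b)=\varphi(sb)\ge 0.
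\]
In particular $ga$ is self-adjoint, whence $ga=ag$.
\end{nproof}

\bn\label{main-rr}
\begin{thms}
For every $C^{*}$-algebra $A$ we have $\rr A\le\dimnuc A$.
\end{thms}

\begin{nproof}
Suppose $\dimnuc A\le n<\infty$. We may assume that $A$ is unital. Let $a_{0},\ldots,a_{n}\in A$ be self-adjoint and let $\varepsilon>0$. Passing to a subalgebra which contains these elements and the unit, we may also assume that $A$ is separable.

Take $h_{0},\ldots,h_{n}$ from Proposition~\ref{colours}. For each $i$, apply Lemma~\ref{signs} to the element $a_{i}$ and the colour $i$, and call the result $g_{i}$. Then
\[
(a_{i}+\varepsilon g_{i})^{2}=a_{i}^{2}+2\varepsilon g_{i}a_{i}+\varepsilon^{2}h_{i}^{2}\ge\varepsilon^{2}h_{i}^{2}.
\]
Since the $h_{i}$ add up to $\be$, we have
\[
\sum_{i=0}^{n}h_{i}^{2}-\frac{1}{n+1}=\sum_{i=0}^{n}\Big(h_{i}-\frac{1}{n+1}\Big)^{2}\ge 0.
\]
Therefore
\[
\sum_{i=0}^{n}(a_{i}+\varepsilon g_{i})^{2}\ge\frac{\varepsilon^{2}}{n+1} \quad\mbox{in } A_{\infty}.
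\]
Represent $g_{i}$ by a sequence $(g_{i,j})_{j}$ of self-adjoint contractions in $A$. For large $j$, the self-adjoint tuple $(a_{i}+\varepsilon g_{i,j})_{i=0}^{n}$ is unimodular, and each entry is within $\varepsilon$ of $a_{i}$.
\end{nproof}

\bn\label{room}
The inductive scheme in the next proof is that of \cite[Lemma~4.2]{NW}. Using finiteness to keep the complement of a small element full goes back to Winter, and appears in this form in \cite[Section~3]{RT}.

\smallskip\noindent
\begin{lms}
Let $A$ be separable and unital, with $\dimnuc A\le n<\infty$ and with all simple quotients stably finite. Then $A$ has $(R_{K})$ for some $K$ depending only on $n$.
\end{lms}

\begin{nproof}
Set
\[
N:=2(n+1),\quad k:=2+2Nn,\quad \kappa:=2k,\quad L:=N\kappa,\quad K:=2L+1.
\]
Let $z\neq 0$ and $y$ be as in Definition~\ref{def-room}, and let $\varepsilon>0$. Let $I$ be the closed ideal of $A$ generated by $z$.

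Starting from $y_{0}:=y$, we construct positive elements $c_{j},c_{j}',y_{j+1}\in\her(y_{j})$ for $j=0,\ldots,n$ such that
\begin{itemize}
\item[(a)] $\kappa[c_{j}]\le 2Nu$,
\item[(b)] $[(z-\varepsilon)_{+}]<_{s}[c_{j}']$,
\item[(c)] $c_{j}'\perp y_{j+1}$,
\item[(d)] $[y_{j}]\le[y_{j+1}]+[c_{j}]$.
\end{itemize}

Suppose that $j\le n$ and that $y_{j}$ has been constructed. Put $t:=2[z]+\sum_{i<j}[c_{i}]$. By (d) we have $2u\le[y_{j}]+u+t$. By (a), and since $\kappa\le K$,
\[
2kt=\kappa t\le(2+2Nn)u=ku.
\]
Lemma~\ref{large} now gives $r\in\mathbb{N}$ with $(r+1)L[z]\le r[y_{j}]$.

Let $D:=\her(y_{j})\cap M_{2}(I)$, and let $d\in D$ be strictly positive. Apply \ref{cuntz}(ii) to the last inequality. The resulting elements $w$ have entries in $I$, because $w^{*}w$ does, so $ww^{*}$ lies in $M_{r}(D)$. It follows that
\begin{equation}\label{e-ideal}
(r+1)L[z]\le r[d].
\end{equation}
Every irreducible representation of $D$ is obtained by restricting an irreducible representation $\pi$ of $M_{2}(I)$ to the closed range of $\pi(d)$. We have $\pi(z\oplus 0)\ne 0$, since $z$ generates $I$. Comparing ranks in \eqref{e-ideal}, we see that this range has dimension at least $L\ge\kappa$. Moreover $\dimnuc D\le n$, so Proposition~\ref{comparison}(ii) applies to $D$.

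Choose $\sigma>0$ with
\[
(r+1)L[(z-\varepsilon/2)_{+}]\le r[(d-\sigma)_{+}].
\]
Take $\varrho^{(1)},\ldots,\varrho^{(N)}:M_{\kappa}\to D$ as in \ref{comparison}(ii), and set
\[
c_{j}:=\sum_{l=1}^{N}\varrho^{(l)}(e_{11}).
\]
Then
\[
\kappa[c_{j}]\le\sum_{l}\kappa[\varrho^{(l)}(e_{11})]=\sum_{l}[\varrho^{(l)}(\be_{\kappa})]\le 2Nu,
\]
which is (a). Since $\varrho^{(l)}(e_{11})\le c_{j}$ for each $l$, we also have
\[
[(d-\sigma)_{+}]\le\sum_{l}\kappa[\varrho^{(l)}(e_{11})]\le L[c_{j}].
\]
So $(r+1)L[(z-\varepsilon/2)_{+}]\le rL[c_{j}]$, and there is $\rho>0$ with
\[
(r+1)L[(z-\varepsilon)_{+}]\le rL[(c_{j}-\rho)_{+}].
\]
Thus (b) holds for $c_{j}':=(c_{j}-\rho)_{+}$.

Let $e\in\her(y_{j})$ be obtained from $c_{j}$ by applying the function $\lambda\mapsto\min\{1,\lambda/\rho\}$, and set
\[
y_{j+1}:=(\be-e)y_{j}(\be-e)\in\her(y_{j}).
\]
Then (c) holds because $(\be-e)c_{j}'=0$. Finally, (d) follows from $[e]\le[c_{j}]$ and
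\[
y_{j}\le 2y_{j}^{\frac12}(\be-e)^{2}y_{j}^{\frac12}+2y_{j}^{\frac12}e^{2}y_{j}^{\frac12}.
\]
This completes the induction.

By (c), the elements $c_{0}',\ldots,c_{n}'\in\her(y)$ are pairwise orthogonal. So (b) and Proposition~\ref{comparison}(i) give
\[
[(z-\varepsilon)_{+}]\le[c_{0}']+\ldots+[c_{n}']\le[y].
\]
As $\varepsilon$ was arbitrary, $[z]\le[y]$.
\end{nproof}

\bn\label{main-formula}
\begin{thms}
Let $A$ be separable and unital, with $\dimnuc A\le n<\infty$. Then $\sr A$ is finite if and only if all simple quotients of $A$ are stably finite. In this case,
\begin{align*}
\max\{1,\rr A\}&=\max\Big\{1,\ \sup_{k}\Big\lceil \frac{d_{k}}{2k-1}\Big\rceil\Big\},\\
\max\{2,\sr A\}&=\max\Big\{2,\ \sup_{k}\Big\lceil \frac{d_{k}+2k-1}{2k}\Big\rceil\Big\}\le\max\{2,\lfloor n/2\rfloor+1\}.
\end{align*}
\end{thms}

\begin{nproof}
The condition on simple quotients is necessary by \ref{rank-facts}(ii). Suppose that it holds. By Lemma~\ref{room}, $A$ has $(R_{K})$ for all large $K$. For such $K$, Proposition~\ref{criterion} and \ref{rank-facts}(i) give
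\[
\max\{1,\rr A\}=\max\{1,\rr(A/J_{K})\},\qquad \max\{2,\sr A\}=\max\{2,\sr(A/J_{K})\}.
\]
The ranks of $A/J_{K}$ are given by \ref{rank-facts}(iii), with $k$ running over the integers less than $K$. Letting $K$ increase proves the two formulas.

The subquotient $J_{k}/J_{k+1}$ is homogeneous with spectrum $X_{k}$, so that
\[
d_{k}=\dimnuc(J_{k}/J_{k+1})\le n.
\]
For $n\ge 1$ it follows that
\[
\Big\lceil\frac{d_{k}+2k-1}{2k}\Big\rceil\le 1+\Big\lceil\frac{n-1}{2}\Big\rceil=\lfloor n/2\rfloor+1.
\]
For $n=0$ the left hand side equals $1$. This proves the last inequality.
\end{nproof}

\bn
\begin{remss}
(i) The algebra $C([0,1]^{n})$ has nuclear dimension $n$, real rank $n$ and stable rank $\lfloor n/2\rfloor+1$. The Toeplitz algebra has nuclear dimension one \cite{BW} and stable rank two \cite{Rie}. So the bounds in \ref{main-rr} and \ref{main-formula} are attained for every $n\ge 1$.

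(ii) The maxima in \ref{main-formula} cannot be dropped. UHF algebras and $\Zh$ have no finite-dimensional representations, and their real ranks are $0$ and $1$, respectively. The Toeplitz algebra and $C(\mathbb{T})$ have the same finite-dimensional representations but different stable ranks.

(iii) We have not decided whether the formula for the real rank persists when $A$ has a simple quotient which is not stably finite. Theorem~\ref{main-rr} and the next theorem do cover such algebras.
\end{remss}

\bn\label{Z-stable}
We finish with the $\Zh$-stable case, which extends to nonsimple algebras the bounds that follow from \cite{Ror04} and \cite{Zha} for simple unital ones. We use three facts from \cite{Ror04}:
\begin{itemize}
\item $x<_{s}y$ implies $x\le y$ in the Cuntz semigroup of a $\Zh$-stable algebra;
\item $\Zh$ has strict comparison with respect to its trace $\tau$;
\item $\Zh$ contains a positive contraction $q$ whose spectral distribution under $\tau$ is Lebesgue measure on $[0,1]$.
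\end{itemize}

\smallskip\noindent
\begin{thms}
For every $C^{*}$-algebra $A$ we have $\rr(A\otimes\Zh)\le 1$. If $A$ is unital, then $\sr(A\otimes\Zh)\in\{1,2,\infty\}$.
\end{thms}

\begin{nproof}
Since $A\otimes\Zh$ is an ideal of $\tilde{A}\otimes\Zh$, we may assume by \ref{rank-facts}(i) that $A$ is unital. Put $B:=A\otimes\Zh$.

If all simple quotients of $B$ are stably finite, then $B$ has $(R_{4})$, by Lemma~\ref{large} with $t=2[z]$ and $k=L=1$. As $B$ has no finite-dimensional representations, Proposition~\ref{criterion} gives $\sr B\le 2$. Otherwise $\sr B=\infty$ by \ref{rank-facts}(ii).

We turn to the real rank. Since $\Zh$ is isomorphic to its infinite tensor power, it suffices to consider a factorization $B=D\otimes\Zh$ and to approximate a pair of self-adjoint contractions $a,b\in D\otimes\be$. Given $\varepsilon>0$, choose $0<\eta<1$ and $\gamma>0$ with
\[
(1+\varepsilon)\eta^{\frac12}<\varepsilon/2 \quad\mbox{and}\quad 48\gamma<\varepsilon\eta.
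\]
Let $F:\mathbb{R}\to[0,1]$ be continuous, equal to $1$ at $0$, and zero outside $(-\gamma,\gamma)$. Put
\[
a':=a+\varepsilon(\be\otimes q),\qquad e:=F(a'),\qquad S:=e+beb,\qquad y:=(\eta-S)_{+}.
\]

We first show that $y$ is full. For the slice map $E:=\mathrm{id}\otimes\tau$ we have
\[
E(e)=\int_{0}^{1}F(a+\varepsilon\lambda)\,d\lambda\le 2\gamma/\varepsilon,
\]
so $\|E(S)\|\le 4\gamma/\varepsilon<\eta$. Since $\Zh$ is simple and nuclear, every nonzero quotient of $B$ has the form $(D/I)\otimes\Zh$. If $y$ vanished in such a quotient, we would have $S\ge\eta$ there. Then $E(S)\ge\eta$ modulo $I$, which is impossible.

Next we show that $8[e]\le 2u$. Let $(G_{l})_{l\in\mathbb{Z}}$ be a partition of unity on $\mathbb{R}$ such that $G_{l}$ vanishes outside $((l-1)\gamma,(l+1)\gamma)$. If $G_{l}(\mu)F(\mu+\varepsilon\lambda)\neq 0$, then $\lambda$ lies in an open interval of length $4\gamma/\varepsilon<1/8$ which depends only on $l$. Let $q_{l}\in\Zh$ be obtained by applying to $q$ a nonnegative continuous function which is nonzero exactly on that interval. Then
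\[
[G_{l}(a)e]\le[G_{l}(a)\otimes q_{l}],
\]
where we regard $a$ as an element of $D$ on the right. Strict comparison gives $8[q_{l}]\le[\be_{\Zh}]$. Only finitely many $G_{l}(a)$ are nonzero, and those with indices of the same parity are pairwise orthogonal. Hence
\[
8[e]\le\sum_{l}[G_{l}(a)\otimes\be]\le 2u.
\]

Since $y+S$ is invertible, $u\le[y]+2[e]$. Let $f$ be as in \ref{cuntz}(iii), with $f([y])=1$. Then $f(u)$ is finite because $y$ is full, and $f(u)\le 1+f(u)/2$. So $f(u)\le 2$ and $f([e])\le 1/2$. Thus $[e]<_{s}[y]$, and therefore $[e]\le[y]$.

Choose $w\in B$ with $w^{*}w=(e-\frac12)_{+}$ and $ww^{*}\in\her(y)$. As in Lemma~\ref{density} we have $\|w^{*}Sw\|\le\eta$, whence
\[
\|w^{*}be\|\le\eta^{\frac12} \quad\mbox{and}\quad \|w^{2}\|\le\eta^{\frac12}.
\]
Put $b':=b+\varepsilon(w+w^{*})$. Suppose that $(a',b')$ is not unimodular. Then some representation has a unit vector $\xi$ with $a'\xi=b'\xi=0$. We have $e\xi=\xi$, and so
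\[
0=\langle w^{*}b'\xi,\xi\rangle=\langle w^{*}be\,\xi,\xi\rangle+\varepsilon/2+\varepsilon\langle(w^{*})^{2}\xi,\xi\rangle.
\]
This contradicts the choice of $\eta$. So $(a',b')$ is a unimodular self-adjoint pair with $\|a'-a\|\le\varepsilon$ and $\|b'-b\|\le 2\varepsilon$.
\end{nproof}

\end{document}
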